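# Sharp symmetry for anisotropic Caffarelli–Kohn–Nirenberg inequalities, and the Yamabe constant of $S^2\times\mathbb R^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the extremals of the $L^2$ Caffarelli–Kohn–Nirenberg inequality whose weights are powers of the distance to an axis. In all large dimensions, and for every subcritical exponent, they are axially symmetric exactly when the symmetric minimizer is linearly stable. In every dimension we obtain an explicit, asymptotically sharp symmetry range. The same method determines the Yamabe constants of $S^k\times\mathbb R^m$ for $m\le6$, and the Ammann–Dahl–Humbert constants for surgeries of dimension one and two.

## 1. Introduction

### Anisotropic inequalities

Li and Yan [LY] determined when the Caffarelli–Kohn–Nirenberg inequalities with weights $|\xi|^\gamma|\xi'|^\mu$ hold, where $\xi=(\xi',\xi_d)\in\mathbb R^d$. We study the extremals in the basic anisotropic case, which goes back to Maz'ya:
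$$\big\||\xi'|^{\mu-1+\frac d2-\frac dq}u\big\|_q\le C\,\big\||\xi'|^{\mu}\nabla u\big\|_2,\qquad d\ge3,\quad 2<q<\tfrac{2d}{d-2}.\tag{1.1}$$

For radial weights the symmetry problem is solved. Dolbeault, Esteban and Loss [DEL] proved that symmetry breaks only through linear instability, and Fan, Li and Zhang [FLZ] extended this to $L^p$ gradients. In that setting the symmetric extremals are explicit.

For (1.1) they are not explicit. Symmetrization and moving planes apply when $\mu\le0$, and symmetry breaks for large $\mu$; see Gazzini–Musina [GM] and Bao–Chen [BC]. To my knowledge the threshold was not known in any dimension.

Let $\mu>0$. Multiplying $u$ by $|\xi'|^{\mu+(d-2)/2}$ turns (1.1) into the minimization of
$$\frac{\int|Du|^2+\lambda u^2}{\|u\|_q^2}\tag{1.2}$$
on $\mathbb H^2\times S^{d-2}$, with $\lambda=(\mu+\frac{d-3}2)^2-\frac14$. Let $U>0$ be a minimizer on $\mathbb H^2$, normalized by $-\Delta U+\lambda U=U^{q-1}$. Let $-\Lambda$ be the lowest eigenvalue of $-\Delta_{\mathbb H^2}+\lambda-(q-1)U^{q-2}$.

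If $\Lambda>d-2$, the second variation at $U$ is negative in the direction of a first spherical harmonic, so no extremal is axially symmetric. We say that *symmetry holds* if the extremals of (1.1) are exactly the multiples, dilates and axial translates of the function given by $U$.

**Theorem 1.** Let $\mu>0$ and $2<q<\frac{2d}{d-2}$.

(a) For every $d\ge3$, symmetry holds if
$$(2\mu+d-3)^2\le\Phi:=\frac{(6-q)(4d-6-q)}{q^2-4}.$$
It fails if $q<4$ and $(2\mu+d-3)^2>\Phi+\frac4{4-q}$.

(b) There is an absolute constant $d_0$ such that, for $d\ge d_0$, symmetry holds if and only if $\Lambda\le d-2$.

### Yamabe constants

At the critical exponent, quotients of the form (1.2) give Yamabe constants $Y$ of products. Let $\mathbb H^m_c$ be the simply connected space of curvature $-c^2$, so that $\mathbb H^m_0=\mathbb R^m$.

It has been conjectured that the Yamabe minimizer of $\mathbb H^m_c\times S^k$, $0\le c<1$, depends only on the first factor [AFP, ADH1]; see also [HP]. Akutagawa, Florit and Petean [AFP] also ask this for other compact factors. The case $m=1$ is known for Einstein factors [Pe]. For $m\ge2$ there were lower bounds, such as $Y(S^2\times\mathbb R^2)\ge0.68\,Y(S^4)$ [PR1], and numerical checks of linear stability [PR2].

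**Theorem 2.** Let $M$ be a closed connected Einstein manifold of dimension $k\ge2$ with $\mathrm{Ric}=k-1$. Suppose that $m\in\{2,3\}$ and $0\le c<1$, or that $2\le m\le6$ and $c=0$. Then $Y(\mathbb H^m_c\times M)$ is attained. The minimizer is unique up to multiples and isometries, and is a radial function on $\mathbb H^m_c$.

Let $\mathcal Y$ denote the smooth Yamabe invariant. If $Z'$ is obtained from a closed $n$-manifold $Z$ by a $j$-dimensional surgery with $j\le n-3$, then $\mathcal Y(Z')\ge\min\{\mathcal Y(Z),\Lambda_{n,j}\}$, where $\Lambda_{n,j}$ is the constant of [ADH1].

**Corollary 3.** For $j=1,2$ and $n\ge j+3$, we have $\Lambda_{n,j}=Y(\mathbb R^{j+1}\times S^{n-j-1})$. Let $Q$ be the ground state of $\Delta Q-Q+Q^3=0$ on $\mathbb R^2$. For every closed surface $\Sigma$,
$$\mathcal Y(S^2\times\Sigma)\ge Y(S^2\times\mathbb R^2)=\Lambda_{4,1}=\sqrt{96\pi}\,\|Q\|_2 .$$

The numerical values below are those computed in [AFP] for the symmetric problem.

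| | Lower bound in [ADH2] | Value |
|---|---|---|
| $\Lambda_{4,1}$ | 38.9 | 59.40… |
| $\Lambda_{5,1}$ | 56.6 | 78.18… |
| $\Lambda_{5,2}$ | 45.1 | 75.39… |

For comparison, the product Einstein metric on $S^2\times S^2$ gives $50.26\ldots$, while $\mathcal Y(\mathbb{CP}^2)=53.31\ldots$ and $\mathcal Y(S^4)=61.56\ldots$.

I have not computed $d_0$. The exact threshold for $d<d_0$, and Theorem 2 for larger $m$, remain open.

### Method

We use identities of Obata type [Ob], taken relative to the non-explicit solution $U$. Their curvature terms need not have the right sign. We correct this with multipliers built from $U$ and, for Theorem 1(b), from its first eigenfunction. The inequality on the compact factor (Lemma 7) is a version of those in [BV, DEL].

## 2. Setting

Let $X=\mathbb H^m_c$ with $m\ge2$ and $0\le c\le1$. Let $M$ be the unit circle ($k=1$), or a closed connected manifold of dimension $k\ge2$ with $\mathrm{Ric}\ge k-1$. We consider (1.2) on $X\times M$. Put
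$$n=\frac{2q}{q-2},\quad N=n-m,\quad \nu=\frac{n-2}2,\quad \sigma=\frac{m-1}{n-1},\quad\theta=1-\sigma=\frac N{n-1}.$$
We assume $N\ge k$ and $N>1$. The critical case is $N=k$. Define $K$ and $\varepsilon$ by
$$\lambda=\frac{n-2}{4(n-1)}\big(N(N-1)K-m(m-1)c^2\big),\qquad\varepsilon=K-c^2 .$$
We assume that $\lambda>-(m-1)^2c^2/4$, so the numerator of (1.2) is coercive. Define $\gamma,\alpha>0$ by
$$4\gamma^2=4\lambda+(m-1)^2c^2=(N-1)^2K+(N-1)\sigma\varepsilon,\qquad (n-2)\alpha=(m-1)c+2\gamma.\tag{2.1}$$
Then $\alpha-c$ has the sign of $\varepsilon$. If $K\le1$, then $2\gamma\le N-1+(1-c)$, so $\alpha\le1$.

Let $r$ be the distance to a point of $X$. Put $s=\sinh(cr)/c$, with $s=r$ if $c=0$, and $\kappa=s'/s$. From now on a prime denotes $\partial_r$, and $\nabla,\Delta,\operatorname{div}$ act on $M$. For functions radial in $X$, the Euler–Lagrange equation is
$$-u''-(m-1)\kappa u'-\Delta u+\lambda u=u^{q-1}.\tag{2.2}$$

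We use the following standard facts; see [MS] for the hyperbolic case. By subcritical concentration-compactness, (1.2) has a minimizer on $X$, and also on $X\times M$ if $N>k$. Minimizers are smooth and have one sign. The minimizer $U>0$ on $X$ can be taken radial and solving (2.2), with $U''(0)<0$, $U'<0$ for $r>0$, and $U'/U\to-\nu\alpha$.

Write
$$U=v^{-\nu},\quad p=\frac{v'}v,\quad\Omega=(q-2)U^{q-2},\quad w=s^{m-1}U^2,\quad b=\frac{w'}w=(m-1)\kappa-(n-2)p .$$
Thus $p\to\alpha$ and $b\to-2\gamma$. We call the problem *rigid* if $U$ is the only positive $H^1$ solution of (2.2).

**Lemma 4.** Every minimizer on $X\times M$ is radial about some point of $X$.

*Proof.* We use Lopes's reflection argument [Lo]. Suppose a totally geodesic hyperplane of $X$ bisects $\int |u|^q$. The even reflections of both halves of $u$ are then minimizers. By unique continuation, $u$ is symmetric in that hyperplane.

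The isometries of $X$ preserving $u$ form a compact group, so they fix a point $o$. Every geodesic through $o$ is orthogonal to a bisecting hyperplane, and that hyperplane must contain $o$. Hence $u$ is invariant under all reflections fixing $o$. ∎

**Lemma 5.** Let $K\le1$, and let $u=UP^{-\nu}$ be a positive $H^1$ solution of (2.2). Then $P$ and $1/P$ are bounded. The first and second derivatives of $P$ are $O(e^{-\varsigma r})$ for some $\varsigma>\max\{0,\alpha-\gamma\}$.

*Proof.* Local elliptic estimates give $u\to0$ at infinity. So $-\Delta_{X\times M}+\lambda-u^{q-2}$ satisfies the $H^1$ comparison principle for large $r$. For small $\epsilon>0$, comparison with $e^{-(\nu\alpha-\epsilon)r}$ gives exponential decay. It follows that $U(1\mp e^{-\epsilon r})$ are a supersolution and a subsolution for large $r$. Thus $F=u/U$ is bounded above and away from zero.

Since $\alpha\le1\le k$, we can choose
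$$\max\{0,\alpha-\gamma\}<\varsigma<\min\{2\alpha,\sqrt{\gamma^2+k}-\gamma\}.$$
We have $F''+bF'+\Delta F=U^{q-2}(F-F^{q-1})=O(e^{-\varsigma r})$. Let $\bar F$ be the mean over $M$. Integrating $(w\bar F')'$ from infinity gives $\bar F'=O(e^{-\varsigma r})$.

By Lichnerowicz's bound $\lambda_1(M)\ge k$, the bounded function $F_1=\|F-\bar F\|_{L^2(M)}$ satisfies $F_1''+bF_1'-kF_1\ge-Ce^{-\varsigma r}$ where it is positive. Comparison gives $F_1=O(e^{-\varsigma r})$. Elliptic estimates finish the proof. ∎

## 3. The symmetric solution

The equation for $U$ reads
$$\Omega=2p'-(n-2)p^2+2(m-1)\kappa p+2\lambda/\nu,\qquad \Omega'=-2p\Omega.\tag{3.1}$$
Define
$$z=\kappa p-c^2,\qquad G=p'+p^2-\kappa p,\qquad g=\Omega/n-p',\qquad f=z-g/\sigma,$$
$$x=\frac p\kappa,\quad y=\frac{c^2}{\kappa^2},\quad t=\frac f{\theta\kappa^2},\quad J=\theta\kappa^2(1+t),\quad e=p'+bp-\frac{n-1}n\Omega .$$
At infinity, $z,f\to c(\alpha-c)$ and $G\to\alpha(\alpha-c)$. Also $G(0)=0$.

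Equation (3.1) is equivalent to each of
$$\begin{aligned}ng+(n-2)G+(N-m)z&=\theta(N-1)\varepsilon,\\ (n-2)(G+\theta z)-n\sigma f&=\theta(N-1)\varepsilon.\end{aligned}\tag{3.2}$$
Differentiating (3.1) gives $g'=(n-2)pg+(m-1)z'$. Let a dot denote $\kappa^{-1}\partial_r$. Using $\kappa'=c^2-\kappa^2$, we obtain
$$\dot z=G-xz,\qquad\dot f=(n-2)(xf-G),\qquad\dot G=-mG+x\big(mf+\theta(z-f)\big),\tag{3.3}$$
$$\dot\kappa=-\kappa(1-y),\qquad\dot y=2y(1-y),\qquad\dot x=x(2-x-y)+G/\kappa^2.\tag{3.4}$$

By (3.2), $e+(N-1)K=\frac{m-1}N\big((n-2)G-mf\big)$. Hence $\beta_0:=\sigma\kappa t=\frac{(m-1)f}{N\kappa}$ satisfies
$$e+(N-1)K+\beta_0'+(b+p)\beta_0=\sigma tz.\tag{3.5}$$
The next lemma shows that the right side is positive for either sign of $\varepsilon$.

**Lemma 6.** Let $\varepsilon\ne0$ and $z_*=\frac{N-1}{n-1}\varepsilon$. Then $z(0)-z_*$ has the sign of $\varepsilon$, and so do $G,z,f,g$ on $(0,\infty)$. In particular, $0<f/z<1$.

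*Proof.* Take $\varepsilon>0$. For $\varepsilon<0$ all signs are reversed. By (3.2) and (3.3),
$$\dot G=((n-2)x-m)G+Nx(z-z_*),\qquad (z-z_*)^{\boldsymbol\cdot}=G-x(z-z_*)-xz_*.\tag{3.6}$$
The off-diagonal coefficients are positive and the source is negative. So the quadrant $\{G\le0,\ z\le z_*\}$ is forward invariant. It is never entered at any $r>0$, because $G(\infty)>0$.

If $z(0)<z_*$, the quadrant is entered immediately. The same happens if $z(0)=z_*$, since then $G=O(r^4)$ while the source is of order $r^2$. Hence $z(0)>z_*$, and $G>0$ near $0$. At a first zero of $G$ we would have $z\le z_*$, which is impossible. So $G>0$.

Now $(vz)'=\kappa vG$ gives $z>0$. Integrating $(v^{2-n}f)'=-(n-2)\kappa v^{2-n}G$ from infinity gives $f>0$. Finally,
$$(wg)'=(m-1)w\,(\kappa\Omega/n-p/s^2),\qquad\Big(\log\frac p{s^2\kappa\Omega}\Big)'=\frac Gp+\frac z\kappa>0 .$$
Since $wg$ vanishes at $0$ and $\infty$, it first increases and then decreases. So $g>0$. ∎

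## 4. Integral identities

Let $u=UP^{-\nu}$ be a positive $H^1$ solution of (2.2). Define
$$T=\tfrac1n\big(P''+2pP'+(m-1)\kappa P'+\Delta P\big),\qquad R=T-pP'+\tfrac\Omega nP,$$
$$h=P''+2pP'-T,\qquad H=\nabla P'+p\nabla P .$$
Note that $(n-1)T=h+(m-1)\kappa P'+\Delta P$. For an arbitrary function $P$, differentiation gives
$$\begin{aligned}h'+bh+\operatorname{div}H&=(n-1)(R'+2pR)+(m-1)\big(\kappa^2P'-\kappa T+fP'\big),\\ H'+bH+\operatorname{div}\nabla^2P-\nabla T&=(n-1)\nabla R+(\mathrm{Ric}+e)\nabla P .\end{aligned}\tag{4.1}$$

Equation (2.2) says that $PR=\frac12(P'^2+|\nabla P|^2)+\frac\Omega{2n}(P^2+1)$. Applying $\partial_r+2p$ and $\nabla$ to it, we get
$$P(R'+2pR)=hP'+H\cdot\nabla P,\qquad P\nabla R=(\nabla^2P-T)\nabla P+P'H.\tag{4.2}$$

Put
$$\langle F\rangle=wv^2\!\int_MP^{1-n}F,\qquad\Gamma=(n-1)\frac{|\nabla P|^2}P,\qquad\Gamma_2=|\nabla^2P|^2+\mathrm{Ric}(\nabla P,\nabla P).$$
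Multiply the two lines of (4.1) by $P'$ and $\nabla P$ respectively, apply $\langle\cdot\rangle$, and integrate by parts on $M$. By (4.2), the derivatives of $P^{1-n}$ cancel the terms containing $R$. This gives
$$\langle hP'\rangle'=\Big\langle\frac{nh^2+h\Delta P}{n-1}+(m-1)JP'^2-\sigma\kappa P'\Delta P+|H|^2-pH\cdot\nabla P\Big\rangle,\tag{4.3}$$
$$\langle H\cdot\nabla P\rangle'=\Big\langle\Gamma_2-\frac{(\Delta P)^2+h\Delta P}{n-1}-\sigma\kappa P'\Delta P+|H|^2+pH\cdot\nabla P+e|\nabla P|^2\Big\rangle.\tag{4.4}$$
Integrating $\operatorname{div}(P^{1-n}P'\nabla P)$, and then differentiating $\langle|\nabla P|^2\rangle$, gives
$$0=\big\langle P'\Delta P+H\cdot\nabla P-p|\nabla P|^2-P'\Gamma\big\rangle,\tag{4.5}$$
$$\langle|\nabla P|^2\rangle'=\big\langle(b+p)|\nabla P|^2+H\cdot\nabla P-P'\Delta P\big\rangle.\tag{4.6}$$
If $K\le1$, Lemma 5 shows that the three differentiated brackets vanish at $r=0$ and $r=\infty$.

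**Lemma 7.** There is an absolute constant $c_0>0$ such that, for $0\le a\le1/k$,
$$\big\langle\Gamma_2-a(\Delta P)^2-(1-a)k|\nabla P|^2\big\rangle\ge c_0\Big(\frac1k-a\Big)\big(\langle\Gamma^2\rangle+|\langle\Gamma\Delta P\rangle|\big).$$

*Proof.* Let $k\ge2$. Define $\zeta$ by $k\nabla^2P(\nabla P,\nabla P)=(\Delta P+(k-1)\zeta)|\nabla P|^2$, with $\zeta=0$ where $\nabla P=0$. Then
$$D:=\frac{k\Gamma_2-(\Delta P)^2}{k-1}-k|\nabla P|^2\ge\zeta^2 .$$
Integrate the divergences of $P^{1-n}(\nabla^2P-\Delta P)\nabla P$ and of $P^{-n}|\nabla P|^2\nabla P$. This gives
$$\langle(\Delta P)^2-k|\nabla P|^2\rangle=\langle D-\Gamma\zeta+\Gamma\Delta P\rangle,$$
$$(k+2)\langle\Gamma\Delta P\rangle=\Big\langle\frac{kn}{n-1}\Gamma^2-2(k-1)\Gamma\zeta\Big\rangle.\tag{4.7}$$
Put $\omega=1-ka\in[0,1]$. Then $k$ times the left side of the lemma equals
$$\Big\langle(k-1+\omega)D+\frac{k\omega}{k+2}\Big(\frac n{n-1}\Gamma^2-3\Gamma\zeta\Big)\Big\rangle\ge\frac\omega2\langle4\zeta^2-3\Gamma\zeta+\Gamma^2\rangle .$$
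The last form is positive definite, and (4.7) completes the proof.

If $k=1$, (4.7) holds without $\zeta$. Wirtinger's inequality for $P^{(1-n)/2}\nabla P$ gives $\langle(\Delta P-\Gamma/2)^2\rangle\ge\langle|\nabla P|^2\rangle$. Hence $\langle(\Delta P)^2-|\nabla P|^2\rangle\ge\langle\Gamma^2\rangle/12$, which suffices. ∎

**Proposition 8.** Let $K\le1$ and $J>0$. Suppose that a bounded $C^1$ function $\beta$ satisfies, on $(0,\infty)$,
$$a:=\frac1{n-1}+\frac{(2\sigma\kappa+\beta)^2}{4(m-1)J}\le\frac1k,\qquad W:=(1-a)k+e+\beta'+(b+p)\beta-\frac{\beta^2}8>0 .$$
Then the problem is rigid.

*Proof.* Let $\mathcal F=\langle hP'+H\cdot\nabla P+\beta|\nabla P|^2\rangle$. Use (4.3), (4.4) and (4.6), complete the squares in $P'$ and $H$, and apply Lemma 7. We get $\mathcal F'\ge W\langle|\nabla P|^2\rangle$. Since $\mathcal F$ vanishes at both ends, $\nabla P=0$.

Integrating (4.3) now gives $P'=0$. The equation then gives $P=1$. ∎

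## 5. Proof of Theorem 1(a)

In Sections 5 and 6 we have $m=2$, $c=1$, $k=d-2$ and $N=\frac4{q-2}>k$. By (2.1),
$$(2\mu+k-1)^2=(N\alpha-1)^2=\frac{N-1}{N+1}(N^2K-1),\qquad\Phi=\frac{N-1}{N+1}(Nk-1).\tag{5.1}$$

**Symmetry.** The hypothesis is $NK\le k$, so $\varepsilon=K-1<0$. We first show that
$$K<1+t<1.\tag{5.2}$$
The upper bound follows from Lemma 6. By (3.2) and (3.3),
$$\dot t=\big(Nx+2(1-y)-n\sigma\big)t+N(x-y)-(N-1)\varepsilon y .$$
Lemma 6 gives $x\le y+\theta t$. So wherever $t=\varepsilon$,
$$\dot t\le\varepsilon\big(\sigma(N^2K-1)+1-y\big)<0 .$$
On the other hand, (5.1) gives $\theta\,(t(\infty)-\varepsilon)=\frac{(N\alpha-1)(1-\alpha)}{N-1}>0$. This proves (5.2).

Take $\beta=\beta_0$ in Proposition 8. Then $Na=1+\frac{\sigma t^2}{4(1+t)}$. Since $\mu>0$, (5.1) gives $N^2K\ge1+\frac{N+1}{N-1}(k-1)^2$. It follows that $N^2K\ge k$ and $1-K\le2(N+1)(N-k)/N^2$. Therefore
$$Na-1\le\frac{\sigma(1-K)}{4K}\le\frac{N-k}{2k},$$
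and so $a\le1/k$.

By (5.2), $(1-a)k\ge(1-a)NK\ge(N-1)K-\sigma t^2/4$. Also $|t|\le2|f|$. So (3.5) gives
$$W\ge\sigma|t|\Big(|z|-\frac{|f|}{8N}-\frac{|t|}4\Big)>0 .$$
The problem is rigid, and symmetry follows from Lemma 4.

**Symmetry breaking.** Conjugate the linearized operator by $U^{q/2}$. It becomes a weighted Laplacian for the finite measure $U^q$, with potential $-V$, where
$$V=\Omega-p'+p^2-bp=NK-2\theta\varepsilon+G+2z,\qquad V'=-npg.\tag{5.3}$$
Hence $\inf V\le\Lambda\le\sup V$.

Let $N>2$, that is, $q<4$. If $K>1$, Lemma 6 gives $\Lambda\ge N>k$. If $K=1$, then $\lambda>0$, and uniqueness of positive solutions [MS] shows that $v$ is a multiple of $\cosh r$. So $\Lambda=N>k$.

If $K<1$, then $V$ is increasing, and (3.2) gives
$$|z|\le\frac{\theta(N-1)}{N-2}(1-K),\qquad\Lambda\ge V(0)\ge NK-\frac{2(1-K)}{N-2}.\tag{5.4}$$
By (5.1), the last hypothesis of part (a) implies $NK>k+\frac2{N-2}$. Thus $\Lambda>k$. ∎

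## 6. Proof of Theorem 1(b)

By Section 5, it remains to prove rigidity when $k$ is large and $\Lambda\le k<NK$. In this case $K<1$ and $NK\le k+1$. Put
$$\delta=1-\frac kN\ge1-K,\qquad\eta=\frac\delta k=\frac1k-\frac1N .$$
All implied constants in this section are absolute.

### Step 1. Bounds for $U$

Lemma 6, (5.3) and (5.4) give
$$|z|+|f|+|V-\Lambda|+|\Lambda-k|\lesssim\delta,\qquad|g|\lesssim\eta K,\qquad K/2\le\kappa p\le1.\tag{6.1}$$
We have $p'=\Omega/n+|g|$ with $\Omega$ decreasing, and $p'(0)\le1+z_*\le K+2/N$. Together with (3.1), this gives
$$0<p'\lesssim K,\qquad\Omega+Np^2=NK+O(1).\tag{6.2}$$

We claim that $xJ\gtrsim K$. First, $J\ge\kappa p-\sigma>0$. For $r\le1$, the claim follows from $J\ge\theta\kappa^2-1\gtrsim\kappa^2$.

For $r\ge1$ we have $Nx\ge2$. By (3.2), $\hat G:=G+\theta\kappa p\ge K/2$. Since $\dot x\le2x$ and $\dot J\le\dot f=N(xJ-\hat G)$,
$$(xJ)^{\boldsymbol\cdot}\le(Nx+2)\,xJ-NxK/2 .$$
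So $xJ$ decreases whenever it is below $K/4$. But $xJ-\hat G\to0$ at infinity, so this never happens. The claim follows, and it implies
$$K\lesssim p\sqrt J\le1,\qquad p^2\lesssim K\le K\kappa^2\lesssim J.\tag{6.3}$$

### Step 2. Bounds for the eigenfunction

Write the positive first eigenfunction as $U\phi$, so that $(w\phi')'=w(\Lambda-\Omega)\phi$. Since $\Omega$ decreases and $w\phi'$ vanishes at both ends, $\psi:=-\phi'/\phi$ is positive. It has a finite limit at infinity.

Put $\rho=p-\psi$. Then
$$\rho'+\rho^2+(\kappa-np)\rho=\Lambda-V,\tag{6.4}$$
$$\mathcal L\rho:=\rho''+(\kappa-np+2\rho)\rho'+(\kappa'-np')\rho=npg.\tag{6.5}$$
We regard $\mathcal L$ as a linear operator with these coefficients. By (3.1), $\mathcal Lp=-p(\Omega+np')-2\psi p'\le-p\Omega$.

Let $\chi=\rho/p<1$, and consider a maximum point of $|\chi|$ on $[0,\infty]$. There (6.4) gives $|\chi|(Np^2-O(1))\lesssim\delta$. Also (6.5) gives $|\chi|\Omega\le n|g|\lesssim\delta$; at $r=0$ we divide by $p$ first, and at infinity $\Omega=0$. Adding these bounds and using (6.2), we obtain
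$$|\rho|\lesssim\eta p.\tag{6.6}$$

Next we show that $|\rho'|\lesssim\eta K$. This holds at $0$ and $\infty$. At an interior critical point of $\rho'$, (6.5) and $p\lesssim Kr$ give
$$|(np-\kappa-2\rho)\rho'|\lesssim\eta K(np+\kappa).$$
This suffices if $np\ge4\kappa$. Otherwise $\kappa^2\ge nK/8$, so $r\le1$ and $nrp\lesssim1$. In that case each of $\kappa\rho$, $V(r)-V(0)$ and $\Lambda-V(0)=2\rho'(0)$ is $O(\eta K)$, and (6.4) gives the bound. Consequently
$$h_0:=g+\rho'-\psi\rho=O(\eta K).\tag{6.7}$$

Consider the *linear mode* $P=\phi(r)\cos(\sqrt\Lambda\,\vartheta)$, where $\vartheta$ runs over a circle of length $2\pi/\sqrt\Lambda$. It satisfies
$$R=0,\quad P'=-\psi P,\quad h=h_0P,\quad H=\rho\nabla P,\quad\Delta P=-\Lambda P .$$
The equation $R=0$ and the first line of (4.1) therefore give
$$h_0=\kappa\psi+\Lambda-(n-1)(p\psi+\Omega/n),\tag{6.8}$$
$$h_0'+(b-\psi+\sigma\kappa)h_0=\Lambda\rho+\sigma\kappa\Lambda-J\psi.\tag{6.9}$$

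### Step 3. An identity that is exact on the linear mode

Let $A$ be the solution, regular at $0$, of
$$\psi A'=2h_0A+E,\qquad E=(1-A)\Omega/n .$$
It exists and has $A(0)>0$, because $\Omega(0)/n>2|h_0(0)|$. It stays positive, because $A'>0$ at any zero. Define $B,\beta,\tau$ by
$$\begin{aligned}\Lambda(B-A)&=(n-1)E-2h_0A,\\ \Lambda\beta&=Ah_0\psi-\Lambda B\rho,\\ \Lambda(\tau-\beta)&=A'h_0+\Lambda(A+B)\sigma\kappa-2AJ\psi .\end{aligned}$$

These functions satisfy
$$B'+p(B-A)+\beta+\tau+2(A+B)\rho=0.\tag{6.10}$$
To check this, put $D=\Lambda(B-A)$. By (6.9), $\Lambda$ times the left side is
$$A'(\Lambda+h_0)+D'+(p+\sigma\kappa)D+2A\big(h_0'+(b+\sigma\kappa)h_0\big).$$
Since $E'=-2pE-A'\Omega/n$, this equals
$$A'\Big(\Lambda-h_0-\frac{n-1}n\Omega+(\kappa-(n-1)p)\psi\Big),$$
which vanishes by (6.8).

Now return to the nonlinear solution $P$. Set
$$\mathcal F=\langle AhP'+BH\cdot\nabla P+\beta|\nabla P|^2\rangle,$$
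$$\mathcal Q(X_1,X_2)=n\sigma AX_1^2+A'X_1X_2+AJX_2^2,\qquad a=\sigma+\frac{\mathcal Q(h_0,-\psi)}{B\Lambda^2}.$$
Differentiate $\mathcal F$ using (4.3), (4.4) and (4.6), and add $\tau$ times (4.5). The coefficients of $h\Delta P$ and $P'\Delta P$ are $\sigma(A-B)$ and $\tau-\beta-(A+B)\sigma\kappa$. By construction, these are the partial derivatives of $\mathcal Q/\Lambda$ at $(h_0,-\psi)$. The coefficient of $H\cdot\nabla P$ is $-2(A+B)\rho$, by (6.10). Hence
$$\begin{aligned}\mathcal F'=\Big\langle&\mathcal Q\Big(h+\frac{h_0}\Lambda\Delta P,\ P'-\frac\psi\Lambda\Delta P\Big)+(A+B)|H-\rho\nabla P|^2\\&-\tau P'\Gamma+B\big(\Gamma_2-a(\Delta P)^2\big)+C_1|\nabla P|^2\Big\rangle\end{aligned}\tag{6.11}$$
for a function $C_1(r)$ that does not depend on $P$ or $M$.

The same computation applies to the linear mode, with $P^{1-n}$ replaced by $1$ and $\Gamma$ by $0$, because $R=0$. For that mode, $\mathcal F$ and the first two terms of (6.11) vanish identically. Therefore $C_1=-B(1-a)\Lambda$.

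### Step 4. Positivity

We have $(E/A)(0)=-2h_0(0)$ and
$$(E/A)'=-2p\,E/A-\frac\Omega{nA\psi}(2h_0+E/A).$$
It follows that $|E/A|\le2\sup|h_0|\lesssim\eta K$. With (6.3), (6.6) and (6.7), this gives
$$B/A=1+O(\eta),\qquad |A'|+|\beta|\lesssim\eta A\sqrt J,\qquad\mathcal Q(X_1,X_2)\ge\tfrac12AJX_2^2 .$$
Also $\mathcal Q(h_0,-\psi)=AJp^2(1+O(\eta))=A(\theta+O(\delta))$. Since $\sigma+\theta/N^2=1/N$, we obtain
$$a>0,\qquad\frac1k-a=\eta\,(1+O(1/k)).$$

We claim that $|\tau|\lesssim\eta A\sqrt J$. Only the difference $(A+B)\sigma\kappa-2AJ\psi/\Lambda$ remains to be estimated. By (6.3), both of its terms are $O(A\sqrt J/k)$. This suffices if $\delta\ge1/4$. If $\delta<1/4$, then (6.1) shows that both terms equal $2A\sigma\kappa(1+O(\delta))$, which also suffices.

Write $P'=X_2+\psi\Delta P/\Lambda$ in the term $\tau P'\Gamma$, and absorb $\tau X_2\Gamma$ into $\mathcal Q$. Since $\Lambda\le k$, (6.11) and Lemma 7 give
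$$\mathcal F'\ge A\eta\Big(\frac{c_0}2-\frac Ck\Big)\big(\langle\Gamma^2\rangle+|\langle\Gamma\Delta P\rangle|\big).$$
The coefficient is positive for large $k$.

Clearly $\mathcal F(0)=0$. At infinity $|A'/A|\lesssim\eta\alpha$, while the logarithmic derivative of $wv^2$ tends to $1-(N-2)\alpha\le-N\alpha/2$. So $\mathcal F(\infty)=0$ by Lemma 5.

Hence $\Gamma=0$, that is, $\nabla P=0$. As before, (4.3) gives $P=1$. ∎

## 7. Yamabe constants

**Proposition 9.** Let $N\ge k\ge2$ and $K=k/N>c^2$. If $m\le3$, or if $c=0$ and $m\le6$, then the problem is rigid.

*Proof.* Here $\varepsilon>0$, so $t>0$ and $x>y$. Put $j=\sqrt{1+t}$, and take
$$\beta=2\sigma\kappa(j-1)=\beta_0-\sigma\kappa(j-1)^2$$
in Proposition 8. This function is bounded, and it gives $a=1/N$. We must show that $W>0$.

Put
$$\Theta=\theta(z-f)/f>0,\qquad L=\dot f/f,\qquad\theta_1=N/(n-2).$$
Then $x-y=t(\Theta+\theta)$ and $\dot t=t(L+2-2y)$. By (3.5),
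$$\mathcal W:=\frac W{\sigma\kappa^2(j-1)^2}=(j+1)^2(\Theta+\theta)+1-y-\Big(1+\frac1j\Big)(L+2-2y)-(m-1)+(n-3)x-\frac\sigma2 .$$
Eliminating $y$ gives
$$\mathcal W=\Big(1+\frac1j\Big)(2\Theta-L+2\theta)-\frac2j(1-x)+(n-2)x-m-\frac\sigma2.\tag{7.1}$$
By (3.3),
$$\dot\Theta=-x\Theta-(\Theta+\theta_1)L,\qquad\dot L=\big((n-2)x-L-m\big)L+(n-2)(\dot x-x\Theta).\tag{7.2}$$

We first show that
$$L<0\quad\Longrightarrow\quad\Theta\ge2-x-y.\tag{7.3}$$
Consider a maximal interval on which $L<0$. If its left endpoint is positive, then $L=0$ and $\dot L\le0$ there, so $\Theta\ge\dot x/x\ge2-x-y$. If the left endpoint is $0$, the same bound follows from $(m+2)L=(n-2)x(2-\Theta(0))+O(r^4)$. Inside the interval,
$$(\Theta+x+y-2)^{\boldsymbol\cdot}\ge-x(\Theta+x+y-2).$$
This proves (7.3).

*The case $c=0$, $m\le6$.* Put $X_1=-L$ and $X_2=\Theta(1+t)-2$. Then (7.2) becomes
$$\begin{aligned}\dot X_1&=\big((n-2)x-L-m-\theta t\big)X_1+(n-2)xX_2,\\ \dot X_2&=\big(\Theta+(1+t)\theta_1\big)X_1-\Theta tX_2-\theta t(1+t)\Theta .\end{aligned}$$
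This system has the same structure as (3.6). The quadrant $\{X_1\le0,\ X_2\le0\}$ is never entered, because $0<f<z\to0$. The argument of Lemma 6 therefore gives $L<0$ on $(0,\infty)$. By (7.3), $\Theta\ge(2-x)_+$.

Using $1-1/j\le t/2$ in (7.1), we get
$$\mathcal W\ge\Big(4\theta-\frac\sigma2\Big)+\big[4(2-x)_+-2(1-x)_++(n-3)x-m\big].$$
The first term is positive, because $\theta\ge2/7$. The bracket is piecewise affine. Its values at $x=0,1,2$ are $6-m$, $N+1$ and $m+2N-6$, and it increases for $x\ge2$. So $\mathcal W>0$.

*The case $c>0$, $m\le3$.* Put $\ell=2-4/n$ and $\mathcal D=2\Theta-L-2\ell(1-x)$. By (7.2),
$$\dot{\mathcal D}=\Big(\frac{n-4}2x-L\Big)\mathcal D-\frac{n-4}2\,\ell\,\big(\dot x-2x(1-x)\big)-\Big(2\ell+2\theta_1-m+\frac{(n-4)^2}{2n}x\Big)L .$$
We have $n\ge4$, $\dot x\ge2x(1-x)$ and $2\ell+2\theta_1\ge m$. Wherever $\mathcal D<0$, (7.3) forces $L\ge0$, so the last two terms are nonpositive. Thus $\mathcal D$ stays negative once it is negative. But $L\to0$ and $x\to\alpha/c>1$, so $\mathcal D>0$ near infinity. Hence $\mathcal D\ge0$ everywhere.

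Now (7.1) gives
$$\mathcal W\ge2\theta+\Big(2\ell+\frac{2(\ell-1)}j\Big)(1-x)+(n-2)x-m-\frac\sigma2 .$$
For fixed $j\ge1$, the right side is affine in $x$, with slope at least $n-4\ell=(n-4)^2/n\ge0$. At $x=0$ it is at least $2\theta+2\ell-m-\sigma/2$. This is positive: $\theta\ge\frac23$ and $\ell\ge1$ when $m=2$, while $\theta\ge\frac12$ and $\ell\ge\frac65$ when $m=3$. ∎

**Proof of Theorem 2.** Up to a constant factor, the Yamabe quotient is (1.2) with $N=k$ and $K=1$.

Take $N$ slightly larger than $k$, and $K=k/N>c^2$. A minimizer then exists. By Lemma 4 and Proposition 9, the infimum on $X\times M$ equals $|M|^{2/n}S_N$, where $S_N$ is the infimum on $X$.

Hölder's inequality and coercivity give $\liminf_{N\downarrow k}S_N\ge S_k$. Passing to the limit for each test function shows that $U$ is a minimizer on $X\times M$ when $N=k$. Lemma 4 and Proposition 9 with $N=k$ give uniqueness. ∎

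**Proof of Corollary 3.** Let $m=j+1$, $k=N=n-m$ and $Y(c)=Y(\mathbb H^m_c\times S^k)$. For $j\le n-4$ or $n\le6$, it is shown in [ADH2, §§2.2–2.3] that $\Lambda_{n,j}\ge\inf_{0\le c\le1}Y(c)$. The definition of $\Lambda_{n,j}$ gives $\Lambda_{n,j}\le Y(0)$, because $Y(0)$ is attained by a bounded $L^2$ function. It remains to prove that $Y(c)\ge Y(0)$.

By Theorem 2 and scaling, $c^{-2k/n}Y(c)$ is, for $0<c<1$, an infimum of affine functions of $c^{-2}$. So $Y$ is locally Lipschitz there. Differentiating at the minimizer gives, for almost every $c$,
$$\frac cY\frac{dY}{dc}=\frac{2k}n-\frac{2k(k-1)}{n-1}\cdot\frac{\int w\,dr}{\int w\Omega\,dr}.$$
This is positive. Indeed, the definition of $e$, (3.5) and Lemma 6 give
$$\int w\Big(\frac{n-1}n\Omega-(k-1)\Big)dr=-\int w\,(e+k-1)\,dr=c^2\int\frac{w\beta_0}\kappa\,dr>0 .$$
Moreover, $\liminf_{c\to0}Y(c)\ge Y(0)$ by [ADH2, §3.1], and $Y(1)=Y(S^n)\ge Y(0)$. Thus $\Lambda_{n,j}=Y(0)$.

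For $m=k=2$ we have $\lambda=1/3$ and $\int U^4=\frac13\int Q^4=\frac23\|Q\|_2^2$. So $Y(0)=6\,(4\pi\int U^4)^{1/2}=\sqrt{96\pi}\,\|Q\|_2$. Finally, by [AFP, Theorem 1.1], the Yamabe constant of $S^2\times\Sigma$ tends to $Y(S^2\times\mathbb R^2)$ as $\Sigma$ is dilated. ∎

## References

- [ADH1] B. Ammann, M. Dahl, E. Humbert, *Smooth Yamabe invariant and surgery*, J. Differential Geom. 94 (2013).
- [ADH2] B. Ammann, M. Dahl, E. Humbert, *Low-dimensional surgery and the Yamabe invariant*, arXiv:1204.1197.
- [AFP] K. Akutagawa, L. Florit, J. Petean, *On Yamabe constants of Riemannian products*, arXiv:math/0603486.
- [BC] J. Bao, X. Chen, *On the anisotropic Caffarelli–Kohn–Nirenberg type inequalities: existence, symmetry breaking region and symmetry of extremal functions*, Commun. Contemp. Math.
- [BV] M.-F. Bidaut-Véron, L. Véron, *Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations*, Invent. Math. 106 (1991).
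- [DEL] J. Dolbeault, M. J. Esteban, M. Loss, *Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces*, Invent. Math. 206 (2016).
- [FLZ] S. Fan, G.-D. Li, J. Zhang, *Symmetry and symmetry breaking for the general-$p$ Caffarelli–Kohn–Nirenberg inequality*, arXiv:2611.38792.
- [GM] M. Gazzini, R. Musina, *Hardy–Sobolev–Maz'ya inequalities: symmetry and breaking symmetry of extremal functions*, Commun. Contemp. Math. 11 (2009).
- [HP] G. Henry, J. Petean, *A note on Yamabe constants of products with hyperbolic spaces*, arXiv:1302.1249.
- [Lo] O. Lopes, *Radial symmetry of minimizers for some translation and rotation invariant functionals*, J. Differential Equations 124 (1996).
- [LY] Y. Y. Li, X. Yan, *Anisotropic Caffarelli–Kohn–Nirenberg type inequalities*, Adv. Math. 419 (2023).
- [MS] G. Mancini, K. Sandeep, *On a semilinear elliptic equation in $\mathbb H^n$*, Ann. Sc. Norm. Super. Pisa 7 (2008).
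- [Ob] M. Obata, *The conjectures on conformal transformations of Riemannian manifolds*, J. Differential Geom. 6 (1971).
- [Pe] J. Petean, *Isoperimetric regions in spherical cones and Yamabe constants of $M\times S^1$*, Geom. Dedicata 143 (2009).
- [PR1] J. Petean, J. M. Ruiz, *Isoperimetric profile comparisons and Yamabe constants*, Ann. Global Anal. Geom. 40 (2011).
- [PR2] J. Petean, J. M. Ruiz, *Stable solutions of the Yamabe equation on non-compact manifolds*, arXiv:1502.01092.
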